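# Rank Methods Cannot Prove Super-Polynomial Lower Bounds for Determinantal Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract**

Jansen [Jan10] shows that generators for non-singular matrix completion (NSMC) are equivalent to super-polynomial lower bounds on the determinantal complexity $\mathrm{dc}(f)$ of explicit polynomials. Most known lower bounds for restricted arithmetic circuits are proved by *rank methods*. These build a matrix $M(f)$ from the coefficients of $f$, and show that its rank is small whenever $f$ is easy.

We prove, without any assumption, that rank methods cannot supply the required hardness. Let $M(f)$ be a matrix of *any size* whose entries are polynomials of degree at most $q$ in the coefficients of an $n$-variate polynomial $f$ of degree at most $d$. Then some $f$ with $\mathrm{dc}(f)=O(n^6d^8q^4/\epsilon^5)$ attains a $1-\epsilon$ fraction of the largest possible rank. Hence no rank method of polynomial degree and inverse polynomial gap separates the permanent from the determinant, or VP from VNP. Earlier barriers for arbitrary linear rank methods concerned depth-three models.

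The proof also gives an unconditional generator for the gap version of NSMC in $N$ variables. Its seed length is $(\log N/\epsilon)^{O(1)}$, independently of the size of the matrix.

## 1 Introduction

Throughout, $\mathbb F$ is a field of characteristic zero. We write $S=\mathbb F[x_1,\ldots,x_n]$, $S_d$ for the forms of degree $d$, and $S_{\le d}$ for the polynomials of degree at most $d$. We study the following relaxation of non-singular matrix completion.

**Problem** $\epsilon$-Gap Matrix Completion.

- Input: A $k\times k$ matrix $M(z)$ of affine linear forms in $N$ variables.
- Promise: Either some $M(a)$ is non-singular, or every $M(a)$ has rank less than $(1-\epsilon)k$.
- Question: Which of the two holds?

Building on Kabanets and Impagliazzo [KI04], Jansen [Jan10] derandomizes the exact problem, for bounded individual degrees, from an explicit family with $\mathrm{dc}(f_m)=m^{\omega(1)}$. He calls the existence of such a family HH2, and proves that it is also necessary for a black-box algorithm. The restriction on individual degrees is removed by the closure of branching programs under factoring [ST20]. This leaves the question of how HH2 could be proved.

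The natural candidates are rank methods. They include partial derivatives [NW97], shifted partial derivatives [GKKS14], Young flattenings [LO13], and the lopsided flattenings behind the constant-depth lower bounds of [LST21]. For depth-four circuits they come within a constant factor in the exponent of separating VP from VNP [KSS14, FLMS15, Tav15]. It is therefore reasonable to hope that a better choice of matrix would finish the job.

We show that no such matrix exists. The link to matrix completion is that a rank method *is* an instance of the gap problem, in which the variables are the coefficients of $f$. We prove that the coefficients of a generic polynomial-size branching program form a generator for all such instances.

## 2 Results

We first fix the two notions that the results compare.

**Definition 2.1** *The* determinantal complexity $\mathrm{dc}(f)$ *is the least size of a matrix of affine linear forms with determinant $f$. A polynomial $f\in S_{\le d}$ has* width at most $W$ *if it is the $(1,1)$ entry of a product of $d$ matrices of size $W\times W$ whose entries are affine linear forms. For $f\in S_d$ we require the entries to be linear forms.*

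Such a product is an algebraic branching program (ABP). It gives $\mathrm{dc}(f)=O(dW)$ [Val79], and a circuit of size $O(ndW^2)$. Width is subadditive under linear combinations.

**Definition 2.2** *A* matrix map of degree $q$ *on a finite-dimensional space $\mathcal V$ is a matrix $M(v)$, of any size, whose entries are polynomials of degree at most $q$ in the coordinates of $v\in\mathcal V$. It is* linear *if the entries are linear forms. We put $\mathrm{rk}(M)=\max_{v\in \mathcal V}\operatorname{rank}M(v)$.*

We do not assume that $M$ is explicit. Our main result is the following.

**Theorem 2.3** *For all $n,d,q\ge1$ and $0<\epsilon<1$ there is $W=O(n^6d^7q^4/\epsilon^5)$ with the following property. For any finitely many matrix maps $M_1,\ldots,M_r$ of degree $q$ on $S_{\le d}$, there is one $f\in S_{\le d}$ of width at most $W$ such that*
$$\operatorname{rank}M_i(f)\ \ge\ (1-\epsilon)\,\mathrm{rk}(M_i)\qquad\text{for all } i.$$

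Allowing several matrices covers arguments that choose a restriction, or a partition of the variables, from a finite family.

**Corollary 2.4** *Let $M_1,\ldots,M_r$ be as above and let $g\in S_{\le d}$. Suppose that every $f\in S_{\le d}$ with $\mathrm{dc}(f)\le s$ satisfies $\operatorname{rank}M_i(f)<(1-\epsilon)\operatorname{rank}M_i(g)$ for some $i$. Then $s=O(n^6d^8q^4/\epsilon^5)$.*

So if $d$, $q$ and $1/\epsilon$ are polynomial in $n$, such an argument proves no super-polynomial lower bound for any $g$, explicit or not. The same holds with circuit size in place of determinantal complexity. For matrix completion we obtain:

**Theorem 2.5** *For all $N\ge2$ and $0<\epsilon<1$ there is a multilinear map $G:\mathbb F^\ell\to\mathbb F^N$ with $\ell=(\log (2N)/\epsilon)^{O(1)}$ such that every matrix $M(z)$ of affine linear forms in $N$ variables satisfies*
$$\max_{b\in\mathbb F^\ell}\operatorname{rank}M(G(b))\ \ge\ (1-\epsilon)\max_{a\in\mathbb F^N}\operatorname{rank}M(a).$$
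*The coefficients of $G$ are $0$ or $1$, and each is computable in time $\mathrm{poly}(\ell)$.*

Most of the work goes into the following special case.

**Theorem 2.6** *For every linear matrix map $M$ on $S_d$ there is a form $f\in S_d$ of width $O(n^6d^7)$ with $\operatorname{rank}M(f)\ge\mathrm{rk}(M)/4$.*

It already determines how far linear rank methods can go at depth four.

**Corollary 2.7** *Let $1\le t\le d$, and let $M$ be a linear matrix map on $S_d$. Suppose $\operatorname{rank}M(f)\le R$ whenever $f\in S_d$ is a product of forms of degree at most $t$. Then $\mathrm{rk}(M)\le(2nd)^{O(d/t)}R$.*

Thus the top fan-in bounds $n^{\Omega(d/t)}$ of [KSS14, FLMS15] are optimal among all linear rank methods, up to the constant in the exponent, when $d\le n^{O(1)}$. A bound of $n^{\omega(d/t)}$ is what depth reduction [Tav15] would require.

### 2.1 Comparison to Other Work

The closest work is that of Efremenko, Garg, Oliveira and Wigderson [EGOW18]. They show that linear rank methods cannot prove tensor rank lower bounds above $2^dn^{\lfloor d/2\rfloor}$, with a similar result for Waring rank. See also [Gał17, GMOW19]. These barriers concern depth-three models, and they leave room for super-polynomial lower bounds.

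For stronger models, the unconditional barriers known to us each treat one family of matrices. This is the case for shifted partial derivatives [ELSW18, GL19], lopsided flattenings [LST22], and partition matrices of multilinear polynomials [RY08, Kus26]. The natural proofs barrier of [FSV18, GKSS17] is more general, but it assumes the existence of succinct hitting sets. Theorem 2.3 constructs them for rank conditions with a gap, and needs no bound on the size of the matrix. To our knowledge it is the first unconditional barrier that applies to all rank methods for general ABPs or circuits.

Rank can be approximated deterministically when the matrix is given [BJP18, BBJP19]. In Theorem 2.5 the generator depends on neither the matrix nor its size.

Several ingredients are borrowed. Decomposing a low-rank symbolic matrix by differentiation, as in Lemma 4.2, is an idea of [EGOW18]. Covers and their lattice structure come from the theory of non-commutative rank [FR04]. Lemma 3.1 is due to Flanders [Fla62]. Lemma 3.3 adapts Petridis's proof of Plünnecke's inequality [Pet12] to modules.

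The barrier has limits, and it does not decide HH2.

- It says nothing if the rank drops by only an exponentially small fraction.
- It does not cover matrices chosen from a continuous family depending on $f$, such as the Hessian at a zero of $f$ [MR04], or the polar degree arguments of [She26, KV26].
- The easy polynomial it produces need not be multilinear. So the rank bound must be one that holds for all easy polynomials of degree at most $d$.

## 3 Preliminaries

For subspaces $U,U'$ we write $UU'$ for the span of all products. For a field $\mathbb K\supseteq\mathbb F$ we write $Z_{\mathbb K}=Z\otimes\mathbb K$.

Consider linear maps $P\to Q$ between finite-dimensional spaces. A *pair* $(Z,Y)$ consists of subspaces $Z\subseteq P$ and $Y\subseteq Q$. Its *size* is $\operatorname{codim}Z+\dim Y$. The *reduction* of a map by $(Z,Y)$ is the induced map $Z\to Q/Y$. Two successive reductions form a single reduction, and their sizes add.

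A pair is a *cover* of a set of maps if all of them reduce to zero. The rank of a map is at most the size of any cover of it. There is a converse up to a factor of two.

**Lemma 3.1 ([Fla62])** *Let $\mathcal B$ be an $\mathbb F$-linear space of matrices over a field $\mathbb K\supseteq\mathbb F$. If $B_0\in\mathcal B$ has maximum rank $r$, then $(\ker B_0,\operatorname{im}B_0)$ is a cover of $\mathcal B$, of size $2r$.*

**Proof.** Choose bases in which $B_0$ is $I_r$ padded with zeros. Let $B\in\mathcal B$ and $i,j>r$. The minor of $B_0+sB$ on rows $1,\ldots,r,i$ and columns $1,\ldots,r,j$ vanishes for all $s\in\mathbb F$. Its coefficient of $s$ is $B_{ij}$, so $B_{ij}=0$. $\square$

Let $X(g,h):P\to Q$ be bilinear in $g$ and $h$. We say that $X$ *factors $g$-first through dimension $r$* if $X(g,h)=B(h)A(g)$, where $A(g):P\to\mathbb F^r$ and $B(h):\mathbb F^r\to Q$ depend linearly on their arguments. Such factorizations survive reductions, and their dimensions add under sums. The next lemma says that factoring in both orders forces a small cover.

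**Lemma 3.2** *If $X$ factors $g$-first through dimension $r_1$ and $h$-first through dimension $r_2$, then the set of all $X(g,h)$ has a cover of size at most $r_1+r_2$.*

**Proof.** Write $X(g,h)=B(h)A(g)=B'(g)A'(h)$, and choose $g_0$ maximizing the rank of $B'(g_0)$. Let $z\in\ker A(g_0)$. For every $h$ we have $B'(g_0)A'(h)z=B(h)A(g_0)z=0$, so $A'(h)z\in\ker B'(g_0)$. By Lemma 3.1, $B'(g)A'(h)z\in\operatorname{im}B'(g_0)$ for every $g$. Hence $(\ker A(g_0),\operatorname{im}B'(g_0))$ is a cover. $\square$

**Lemma 3.3 (cf. [Pet12])** *Let $E$ be a finite-dimensional subspace of an $S$-module, with $\dim S_1E\le b$. Then there is a subspace $K\subseteq E$ of codimension at most $b$ such that $\dim S_mK\le b$ for all $m\ge1$.*

**Proof.** Choose $K\subseteq E$ maximizing $\dim K-\dim S_1K$. Comparison with $E$ shows that $K$ has codimension at most $b$. Put $L=S_1K$, so that $\dim L\le b$.

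Let $c_1,\ldots,c_r$ be a basis of $S_m$, and define
$$K_i=\Big\{v\in K: c_iv\in\sum_{j<i}c_jK\Big\},\qquad L_i=\Big\{v\in L: c_iv\in\sum_{j<i}c_jL\Big\}.$$
Then $\dim S_mK=\sum_i(\dim K-\dim K_i)$ and $\dim S_mL=\sum_i(\dim L-\dim L_i)$. Since $S$ is commutative, $S_1K_i\subseteq L_i$. By the choice of $K$,
$$\dim L-\dim L_i\le\dim S_1K-\dim S_1K_i\le\dim K-\dim K_i.$$
Summing over $i$ gives $\dim S_{m+1}K=\dim S_mL\le\dim S_mK$. The lemma follows by induction on $m$. $\square$

Let $R_L=\mathbb F[t_1,\ldots,t_L]/(t_1^2,\ldots,t_L^2)$.

**Lemma 3.4** *Multiplication by $t_1+\cdots+t_L$ on $R_L$ has a kernel of dimension $\binom{L}{\lfloor L/2\rfloor}\le2^L/\sqrt L$.*

**Proof.** From degree $i$ to degree $i+1$, the map is the inclusion matrix of $i$-subsets in $(i+1)$-subsets of an $L$-set. In characteristic zero this matrix has full rank [Got66]. The kernel dimensions $\max\big(0,\binom Li-\binom L{i+1}\big)$ sum to $\binom L{\lfloor L/2\rfloor}$. $\square$

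## 4 Adding a Layer to the Branching Program

In Sections 4 and 5, $M$ is a linear matrix map on $S_d$ and $D=\mathrm{rk}(M)\ge1$. After passing to a submatrix, we may assume that $M(f):P\to Q$ with $\dim P=\dim Q=D$.

We explain the plan for Theorem 2.6. We choose the layers of an ABP one at a time, as spaces $U_j\subseteq S_j$ with $U_{j+1}\subseteq S_1U_j$, keeping the rank of $M$ on $U_jS_{d-j}$ large. The obvious choice multiplies the width by $n$ in each step. Even a constant factor per step would be too much.

We therefore track a quantity $\rho_w(U_j)$ with a parameter $w$ that is separate from the width. Adding a layer increases $w$ by only an *additive* $n^2+3$ (Lemma 4.3). The new layer can then be cut down to dimension $\mathrm{poly}(w,d)$ *without changing* $w$ (Lemma 5.1). In this way the width never feeds back into $w$.

**Definition 4.1** *Let $U\subseteq S_j$ be a subspace. Let $\mathbf h$ be the form of degree $d-j$ with indeterminate coefficients, and let $\mathbb K$ be the field of rational functions in them. A* certificate *for $U$ is a tuple $\theta=(Z,Y,Z',Y')$ such that:*

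1. *$Z\subseteq P$ and $Y\subseteq Q$ are subspaces over $\mathbb F$;*
2. *$Z'\subseteq Z_{\mathbb K}$ and $Y_{\mathbb K}\subseteq Y'\subseteq Q_{\mathbb K}$ are subspaces over $\mathbb K$;*
3. *$M(u\mathbf h)Z'\subseteq Y'$ for all $u\in U$.*

*Put*
$$a(\theta)=\operatorname{codim}Z+\dim Y,\qquad b(\theta)=\dim(Z_{\mathbb K}/Z')+\dim(Y'/Y_{\mathbb K}).$$
*For an integer $w\ge1$, the* cost *of $\theta$ is $c_w(\theta)=a(\theta)+w\,b(\theta)$. Let $\rho_w(U)$ be the least cost of a certificate for $U$.*

So a certificate is a cover in which the part that depends on $\mathbf h$ is charged $w$ times. Taking all four subspaces to be zero gives a certificate of cost $D$.

**Lemma 4.2** *Let $G\subseteq S_j$ have a certificate $\theta$ with $a(\theta)=a$ and $b(\theta)=b$. After reduction by a pair of size at most $a+b$,*
$$M(gh)=B(h)A(g)+B'(g)A'(h)\qquad(g\in G,\ h\in S_{d-j}),$$
*where the two terms factor through dimensions $b_1$ and $b_2$ with $b_1+b_2=b$.*

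**Proof.** First reduce by $(Z,Y)$. Let $C$ be a matrix over $\mathbb K$ whose $b_1$ columns form a basis of $Y'/Y_{\mathbb K}$. Let $R$ be a matrix with $b_2$ independent rows and kernel $Z'$ in $Z_{\mathbb K}$.

Every matrix that maps $Z'$ into the column space of $C$ has the form $CX_1+X_2R$. Apply this to a basis of $G$ and extend linearly. We get
$$M(g\mathbf h)=C(\mathbf h)X_1(g,\mathbf h)+X_2(g,\mathbf h)R(\mathbf h),$$
where $X_1,X_2$ are linear in $g$ and rational in $\mathbf h$.

Choose $h_0\in S_{d-j}$ at which all entries are defined. Let $\partial_h$ denote the derivative at $h_0$ in direction $h$. The left side is linear in $\mathbf h$, so
$$M(gh)=(\partial_hC)\,X_1(g,h_0)+X_2(g,h_0)\,(\partial_hR)+C(h_0)\,\partial_hX_1+(\partial_hX_2)\,R(h_0).$$
The first two terms have the required form. The last two vanish after reduction by $(\ker R(h_0),\operatorname{im}C(h_0))$, which has size at most $b$. $\square$

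**Lemma 4.3** *For $j<d$ and every subspace $U\subseteq S_j$, we have $\rho_w(U)\le\rho_{w+n^2+3}(S_1U)$.*

**Proof.** Put $m=d-j$. Take any certificate for $S_1U$, with parameters $a$ and $b$. We construct a certificate for $U$ with parameters at most $a+(n^2+3)b$ and $b$. This proves the lemma.

Reduce $M$ as in Lemma 4.2, with $G=S_1U$. For $u\in U$ and linear forms $\ell_1,\ldots,\ell_m$, define the multilinear maps
$$X^+=B(\ell_2\cdots\ell_m)\,A(u\ell_1),\qquad X^-=B'(u\ell_1)\,A'(\ell_2\cdots\ell_m).$$
Their sum is $M(u\ell_1\cdots\ell_m)$, which is symmetric in $\ell_1,\ldots,\ell_m$.

*Step 1: making each term symmetric.* There is nothing to do if $m=1$. Otherwise, let $\widetilde X^\pm$ be $X^\pm$ with $\ell_1$ and $\ell_2$ interchanged. Symmetry of the sum gives
$$\Delta:=X^+-\widetilde X^+=\widetilde X^--X^-.$$
View these maps as bilinear in $g=u\otimes\ell_1$ and $h=\ell_2\otimes\cdots\otimes\ell_m$. Writing $\ell_i=\sum_p\ell_{i,p}x_p$, we have
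$$\widetilde X^+=\sum_{p,p'=1}^n\big[\ell_{2,p'}B(x_p\ell_3\cdots\ell_m)\big]\big[\ell_{1,p}A(ux_{p'})\big].$$
So $\widetilde X^+$ factors $g$-first through dimension $n^2b_1$. In the same way, $\widetilde X^-$ factors $h$-first through dimension $n^2b_2$.

Hence $\Delta$ factors $g$-first through dimension $(n^2+1)b_1$, and $h$-first through dimension $(n^2+1)b_2$. By Lemma 3.2, a further reduction of size at most $(n^2+1)b$ makes $\Delta$ zero.

Now $X^+$ and $X^-$ are invariant under exchanging $\ell_1$ and $\ell_2$. They were already symmetric in $\ell_2,\ldots,\ell_m$, so they are fully symmetric. They therefore define bilinear maps $X^\pm(u,h)$ on $U\times S_m$. Let $P_1$ and $Q_1$ be the source and target after the reductions made so far. We have
$$M(uh)=X^+(u,h)+X^-(u,h),$$
and, for $\ell\in S_1$ and $h'\in S_{m-1}$,
$$X^+(u,\ell h')=B(h')A(u\ell),\qquad X^-(u,\ell h')=B'(u\ell)A'(h').\tag{1}$$

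*Step 2: moving the factorization back by one degree.* The space $\bigoplus_{i\ge0}\operatorname{Hom}(S_i,Q_1)$ is an $S$-module under $(f\varphi)(h)=\varphi(fh)$. Here $f\varphi=0$ if $f$ is a form of degree greater than $i$ and $\varphi\in\operatorname{Hom}(S_i,Q_1)$.

Let $E\subseteq\operatorname{Hom}(S_m,Q_1)$ be spanned by the maps $h\mapsto X^+(u,h)p$, for $u\in U$ and $p\in P_1$. By (1), every element of $S_1E$ has the form $h'\mapsto B(h')v$ with $v\in\mathbb F^{b_1}$. Thus $\dim S_1E\le b_1$.

Lemma 3.3 gives $K\subseteq E$ of codimension at most $b_1$ such that
$$Y_1:=S_mK\subseteq\operatorname{Hom}(S_0,Q_1)=Q_1$$
has dimension at most $b_1$. Every $\varphi\in K$ takes its values in $Y_1$. Choose $\varphi_1,\ldots,\varphi_{b_1}$ spanning $E$ modulo $K$. For the generic form $\mathbf h$ of degree $m$ and every $u\in U$,
$$\operatorname{im}X^+(u,\mathbf h)\ \subseteq\ Y_1':=(Y_1)_{\mathbb K}+\operatorname{span}_{\mathbb K}\{\varphi_1(\mathbf h),\ldots,\varphi_{b_1}(\mathbf h)\}.$$

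By (1), the same argument applies to the transpose of $X^-$. Taking annihilators gives a subspace $Z_1\subseteq P_1$ of codimension at most $b_2$, and a subspace $Z_1'\subseteq(Z_1)_{\mathbb K}$ of codimension at most $b_2$, such that every $X^-(u,\mathbf h)$ vanishes on $Z_1'$.

It follows that $M(u\mathbf h)Z_1'\subseteq Y_1'$ for all $u\in U$. Pulling $(Z_1,Y_1,Z_1',Y_1')$ back to $P$ and $Q$ gives a certificate for $U$. Its first parameter is at most $(a+b)+(n^2+1)b+b$, and its second is at most $b$. $\square$

## 5 Keeping the Layers Narrow

**Lemma 5.1** *For every subspace $G\subseteq S_j$ and every integer $w\ge1$, there is a subspace $U\subseteq G$ with*
$$\dim U\le10^6w^3d^4\qquad\text{and}\qquad\rho_w(U)\ge\rho_w(G)-\frac D{2d}.$$

**Proof.** For a certificate $\theta$, put $s(\theta)=\dim Z'+\dim Y'$, so that $0\le s(\theta)\le2D$. If $\theta$ and $\tilde\theta$ are certificates for $U$, then so are their componentwise intersection $\theta\wedge\tilde\theta$ and their componentwise sum $\theta\vee\tilde\theta$. Both $c_w$ and $s$ are affine functions of the four dimensions. Hence each of them satisfies
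$$\phi(\theta\wedge\tilde\theta)+\phi(\theta\vee\tilde\theta)=\phi(\theta)+\phi(\tilde\theta).\tag{2}$$

Set
$$J=48wd,\qquad\sigma=\frac1{8dJ},\qquad\eta=\frac{\sigma D}J.$$
For $0\le k\le J+1$, define $\phi_k=c_w+k\sigma s$. Let $F_k(U)$ be the minimum of $\phi_k$ over the certificates for $U$. The zero certificate shows that $0\le F_k(U)\le D$, and $F_k$ is non-decreasing in $U$.

*Step 1: choosing $U$.* Start with $U=0$. While there are $g\in G$ and $1\le k\le J$ with $F_k(U+\mathbb Fg)>F_k(U)+\eta$, add $g$ to $U$. Each step increases $\sum_{k=1}^JF_k(U)$ by more than $\eta$. So there are at most
$$JD/\eta=8dJ^3\le10^6w^3d^4$$
steps. At the end,
$$F_k(U+\mathbb Fg)\le F_k(U)+\eta\qquad\text{for all }g\in G\text{ and }1\le k\le J.\tag{3}$$

*Step 2: choosing $k$.* Let $\theta_k$ attain $F_k(U)$, for $0\le k\le J+1$. The sum $\sum_{k=1}^J\big(s(\theta_{k-1})-s(\theta_{k+1})\big)$ telescopes and is at most $4D$. Fix $1\le k\le J$ with $s(\theta_{k-1})-s(\theta_{k+1})\le4D/J$.

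Call a certificate $\theta$ for $U$ *good* if $\phi_k(\theta)\le F_k(U)+\eta$. For a good $\theta$ and either choice of sign,
$$\phi_k(\theta)\le\phi_k(\theta_{k\pm1})+\eta,\qquad\phi_{k\pm1}(\theta)\ge\phi_{k\pm1}(\theta_{k\pm1}).$$
Subtracting these inequalities gives
$$s(\theta_{k+1})-\eta/\sigma\ \le\ s(\theta)\ \le\ s(\theta_{k-1})+\eta/\sigma.$$
So the values of $s$ on any two good certificates differ by at most $4D/J+2\eta/\sigma=6D/J$.

*Step 3: extending $\theta_k$ to $G$.* Write $\theta_k=(Z,Y,Z',Y')$. Let $g\in G$, and let $\tilde\theta=(\tilde Z,\tilde Y,\tilde Z',\tilde Y')$ attain $F_k(U+\mathbb Fg)$. By (3), $\tilde\theta$ is a good certificate for $U$.

By (2), the values of $\phi_k$ on $\theta_k\wedge\tilde\theta$ and $\theta_k\vee\tilde\theta$ sum to at most $2F_k(U)+\eta$. Each is at least $F_k(U)$, so both certificates are good.

The map $M(g\mathbf h)$ sends $Z'\cap\tilde Z'$ into $Y'+\tilde Y'$. Hence its reduction by $(Z',Y')$ has rank at most
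$$\dim\frac{Z'}{Z'\cap\tilde Z'}+\dim\frac{Y'+\tilde Y'}{Y'}\ \le\ s(\theta_k\vee\tilde\theta)-s(\theta_k\wedge\tilde\theta)\ \le\ \frac{6D}J.$$
This holds for every $g\in G$. By Lemma 3.1, these reductions have a common cover over $\mathbb K$ of size at most $12D/J$. Combining it with $(Z',Y')$, and keeping $(Z,Y)$, gives a certificate for $G$. Therefore
$$\rho_w(G)\le c_w(\theta_k)+\frac{12wD}J.$$
Finally, $c_w(\theta_k)\le F_k(U)\le\rho_w(U)+2J\sigma D$. Both $12wD/J$ and $2J\sigma D$ equal $D/(4d)$. $\square$

### 5.1 Proof of Theorem 2.6

Put $w_j=1+j(n^2+3)$ and $U_0=S_0$. For the generic form $\mathbf h$ of degree $d$, the matrix $M(\mathbf h)$ has rank $D$. So every certificate for $U_0$ has $a+b\ge D$, and $\rho_{w_0}(U_0)=D$.

Given $U_j$ with $j<d$, apply Lemma 5.1 to $G=S_1U_j$ with $w=w_{j+1}$, and call the result $U_{j+1}$. By Lemma 4.3,
$$\rho_{w_{j+1}}(U_{j+1})\ \ge\ \rho_{w_{j+1}}(S_1U_j)-\frac D{2d}\ \ge\ \rho_{w_j}(U_j)-\frac D{2d}.$$
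Hence $\rho_{w_d}(U_d)\ge D/2$.

Any cover of $\{M(f):f\in U_d\}$ is a certificate for $U_d$ with $b=0$, so it has size at least $D/2$. By Lemma 3.1, some $f\in U_d$ has $\operatorname{rank}M(f)\ge D/4$.

All the $U_j$ have dimension at most $W_0=10^6w_d^3d^4=O(n^6d^7)$. For each $j$, choose a row vector $u_j$ of $W_0$ elements spanning $U_j$. Take $u_0=(1,0,\ldots,0)$, and let $f$ be the first entry of $u_d$. Since $U_{j+1}\subseteq S_1U_j$, there is a matrix $L_{j+1}$ of linear forms with $u_{j+1}=u_jL_{j+1}$. Then $f$ is the $(1,1)$ entry of $L_1\cdots L_d$. $\square$

## 6 From a Quarter of the Rank to Almost All of It

The next lemma closes the gap and also removes the assumption of linearity. Its proof uses variables of square zero, on which any polynomial matrix depends linearly.

**Lemma 6.1** *Let $\mathcal X\subseteq\mathcal V$. Suppose that every linear matrix map $M'$ on $\mathcal V$ has $\operatorname{rank}M'(x)\ge\mathrm{rk}(M')/4$ for some $x\in\mathcal X$. Then for every matrix map $M$ of degree $q\ge1$ and every $0<\epsilon<1$, some linear combination $v$ of at most $200q^4/\epsilon^5$ elements of $\mathcal X$ satisfies $\operatorname{rank}M(v)\ge(1-\epsilon)\mathrm{rk}(M)$.*

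**Proof.** Let $D=\mathrm{rk}(M)$, and assume $D\ge1$. For a list $\mathbf v=(v_1,\ldots,v_m)$ in $\mathcal V$, the matrix $M(\sum_it_iv_i)$ has entries in $R_m$. It defines an $\mathbb F$-linear map between free $R_m$-modules. Let $\Phi(\mathbf v)$ be the rank of this map over $\mathbb F$, divided by $2^m$. The order of the list is irrelevant. We need three properties.

*(a) $\Phi(\mathbf v)\le\max_{c\in\mathbb F^m}\operatorname{rank}M(\sum_ic_iv_i)\le D$.*

Replace the relations $t_i^2=0$ by $t_i^2=\lambda t_i$. In the basis of multilinear monomials, the map depends polynomially on $\lambda$. So its rank at $\lambda=0$ is at most its rank at some $\lambda\ne0$. For such a $\lambda$, the map is the direct sum of the $2^m$ matrices $M(\sum_ic_iv_i)$ with $c\in\{0,\lambda\}^m$.

*(b) There is a linear matrix map $M_{\mathbf v}$ on $\mathcal V$ with $\Phi(\mathbf v,u)=\Phi(\mathbf v)+2^{-m-1}\operatorname{rank}M_{\mathbf v}(u)$ for all $u$.*

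Use the decomposition $R_{m+1}=R_m\oplus t_{m+1}R_m$. The map for $(\mathbf v,u)$ has the block form
$$\begin{pmatrix}X&0\\X'(u)&X\end{pmatrix},$$
where $X$ is the map for $\mathbf v$ and $X'(u)$ is linear in $u$. Its rank is $2\operatorname{rank}X$ plus the rank of the reduction of $X'(u)$ by $(\ker X,\operatorname{im}X)$. Take $M_{\mathbf v}(u)$ to be this reduction. In particular, extending a list never decreases $\Phi$.

*(c) Let $\operatorname{rank}M(g)=D$, and let $g^{(L)}$ be the list of $L$ copies of $g$. Then $\Phi(g^{(L)})\ge(1-q/\sqrt L)D$.*

The matrix $M(sg)$ over $\mathbb F[s]$ has rank $D$. Let $e_1,\ldots,e_D$ be the orders of vanishing at $s=0$ of the nonzero entries of its Smith normal form. The product of these entries divides a nonzero $D\times D$ minor, so $\sum_ie_i\le qD$. Now substitute $s=t_1+\cdots+t_L$. The $i$th entry becomes a unit times $s^{e_i}$. By Lemma 3.4, its kernel has dimension at most $e_i2^L/\sqrt L$. Summing over $i$ proves (c).

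Set $L=\lceil4q^2/\epsilon^2\rceil\le5q^2/\epsilon^2$ and $\eta=\epsilon D/(2L)$. By (c), $\Phi(g^{(L)})\ge(1-\epsilon/2)D$. We remove the copies of $g$ one at a time, while building a list $\mathbf x$ of elements of $\mathcal X$. Initially $\mathbf x$ is empty.

Suppose $j\ge1$ copies remain. As long as
$$\Phi(\mathbf x,g^{(j)})-\Phi(\mathbf x,g^{(j-1)})>\eta,$$
apply the hypothesis to the linear map that (b) gives for the list $(\mathbf x,g^{(j-1)})$. It yields $x\in\mathcal X$ whose addition raises $\Phi(\mathbf x,g^{(j-1)})$ by more than $\eta/4$. Append $x$ to $\mathbf x$.

By (a), this happens at most $4D/\eta=8L/\epsilon$ times. By (b), it never lowers $\Phi(\mathbf x,g^{(j)})$. When it stops, we remove one copy of $g$ and lose at most $\eta$.

After all $L$ copies are removed,
$$\Phi(\mathbf x)\ge(1-\epsilon/2)D-L\eta=(1-\epsilon)D,$$
and $\mathbf x$ has at most $8L^2/\epsilon\le200q^4/\epsilon^5$ elements. Property (a) gives the required linear combination. $\square$

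### 6.1 Proof of Theorem 2.3 and Corollaries 2.4 and 2.7

Homogenization identifies $S_{\le d}$ with the forms of degree $d$ in $n+1$ variables. By Theorem 2.6, the polynomials of width at most some $W_0=O(n^6d^7)$ satisfy the hypothesis of Lemma 6.1. Put $W=\lceil200q^4/\epsilon^5\rceil W_0$. For each $i$ we obtain a polynomial of width at most $W$ on which $M_i$ has rank at least $(1-\epsilon)\mathrm{rk}(M_i)$.

It remains to find one polynomial that works for all $i$. Let $f_y$ be the $(1,1)$ entry of $L_1\cdots L_d$, where the $L_j$ are $W\times W$ matrices with entries
$$(L_j)_{\alpha\beta}=y_{j,\alpha,\beta,0}+\sum_{p=1}^ny_{j,\alpha,\beta,p}\,x_p.\tag{4}$$
For each $i$, the set of $y$ with $\operatorname{rank}M_i(f_y)\ge(1-\epsilon)\mathrm{rk}(M_i)$ is a nonempty Zariski open subset of an affine space. Since $\mathbb F$ is infinite, these finitely many sets have a common point. This proves Theorem 2.3.

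The resulting $f$ has $\mathrm{dc}(f)=O(dW)$, and $\operatorname{rank}M_i(f)\ge(1-\epsilon)\operatorname{rank}M_i(g)$ for every $i$. Under the hypothesis of Corollary 2.4 we must therefore have $s<\mathrm{dc}(f)$, which proves that corollary.

For Corollary 2.7, let $f$ be the form given by Theorem 2.6, of width $W_0$. Divide its $d$ matrices into $p=\lceil d/t\rceil$ consecutive groups of at most $t$. Multiplying out each group writes $f$ as a sum of $W_0^{p-1}$ products of forms of degree at most $t$. Since $M$ is linear, $\mathrm{rk}(M)\le4\operatorname{rank}M(f)\le4W_0^{p-1}R$. $\square$

## 7 Constructing the Generator

**Proof of Theorem 2.5.** Take $n=d=\lceil\log_2N\rceil$ and $q=1$, and let $W$ be given by Theorem 2.3. Let $G(y)$ list the coefficients of the first $N$ multilinear monomials in the polynomial $f_y$ defined by (4). The seed length is
$$\ell=d(n+1)W^2=(\log(2N)/\epsilon)^{O(1)}.$$

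A matrix $M(z)$ of affine linear forms becomes a matrix map of degree $1$ on $S_{\le d}$ when $z$ is read as these $N$ coefficients. Its maximum rank is unchanged. Every polynomial of width at most $W$ equals $f_y$ for some $y$, so Theorem 2.3 gives the rank bound.

Each monomial of $G(y)$ takes one seed variable from each matrix $L_j$, so $G$ is multilinear. A monomial in $y$ has coefficient $1$ in a given coordinate if it describes a path from index $1$ to index $1$ whose labels multiply to the corresponding monomial in $x$. Otherwise its coefficient is $0$. This can be checked in time $\mathrm{poly}(\ell)$. $\square$
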